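\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\SL}{\mathrm{SL}}

\title{Transitive and non-transitive Anosov flows\\ on the same high dimensional manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every dimension $n\ge 7$ with $n\equiv 3 \pmod 4$ we construct a closed manifold which carries both a transitive and a non-transitive Anosov flow. Such manifolds were known only in dimension three. More generally, any finite list of finite connected partially ordered sets is realized by the spectral decompositions of Anosov flows on a single closed $n$-manifold.

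\medskip\noindent\textbf{Keywords:} Anosov flow, transitivity, Smale order, torus bundle, quaternion order.
\end{abstract}

\section{Introduction}

How much of the dynamics of an Anosov flow is dictated by the manifold which carries it? A basic test case, raised by Katok, is whether the manifold decides if the flow is transitive. Non-transitive Anosov flows were discovered by Franks and Williams~\cite{FW}, and in dimension three the question was answered by B\'eguin, Bonatti and Yu.

\begin{theorem}[\cite{BBY}]
Some closed orientable $3$-manifold carries both a transitive and a non-transitive Anosov flow.
\end{theorem}

This cannot happen in dimension four, where every Anosov flow has codimension one and is therefore transitive~\cite{Ve}. In particular, the infinitely many Anosov flows which Fenley, Mann and Potrie~\cite{FMP} found on a single $4$-manifold are all transitive. Constructions of non-transitive flows in higher dimensions are proposed in~\cite{FW,BBGR}. They do not address Katok's question, and we do not rely on them. To our knowledge the question has remained open in every dimension above four.

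\begin{theorem}\label{thm_both}
For every $n\ge 7$ with $n\equiv 3\pmod 4$ there is a closed orientable aspherical $n$-manifold which carries both a transitive and a non-transitive $C^\infty$ Anosov flow.
\end{theorem}

In fact we can prescribe the whole spectral decomposition. For periodic orbits $p,q$ of an Anosov flow, write $p\succeq q$ if $W^u(p)\cap W^s(q)\ne\varnothing$. This is a preorder, and the closures of its equivalence classes are the basic sets. The resulting partial order on the finite set of basic sets is the \emph{Smale order} of the flow. It has one element exactly when the flow is transitive. On a connected manifold it is \emph{connected}, meaning that its Hasse diagram is a connected graph. There is no other restriction, even on several flows at once.

\begin{theorem}\label{thm_posets}
Let $P_1,\dots,P_m$ be finite connected partially ordered sets and let $k\ge0$. There is a closed orientable aspherical manifold of dimension $4k+3$ which carries $C^\infty$ Anosov flows $\Phi_1,\dots,\Phi_m$ such that the Smale order of $\Phi_i$ is isomorphic to $P_i$.
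\end{theorem}

Both theorems follow from a statement about graphs. We order the strongly connected components of a directed graph by the existence of directed paths.

\begin{theorem}\label{thm_graph}
Let $\cG$ be a finite connected graph with at least one edge and no loops (multiple edges are allowed), and let $k\ge 0$. There is an orientable $\T^{4k}$-bundle $E$ over a closed orientable $3$-manifold with the following property. For every orientation of the edges of $\cG$, the manifold $E$ carries a $C^\infty$ Anosov flow whose Smale order is the ordered set of strongly connected components. The strong stable and unstable bundles of these flows have dimension $2k+1$.
\end{theorem}

We place a finite cover of Tomter's algebraic flow~\cite{To} at each vertex of $\cG$, and perform a Franks--Williams gluing along each edge. As in~\cite{BBY}, an edge is reversed by exchanging an attracting and a repelling DA (derived from Anosov) deformation, which does not change the manifold.

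The difficulty is in the torus fibers. Barthelm\'e, Bonatti, Gogolev and Rodriguez Hertz~\cite[Section~2.2]{BBGR} observed that, for suspensions of products, an affine Franks--Williams gluing matches the stable directions of the fiber with the unstable ones. In Tomter's flow these directions vary with the base point. We find an integral involution of the fiber which uses this variation to keep them transverse, whichever way the edge is oriented. To handle orbits which cross infinitely many gluings, we spread the gluings out in a long cyclic cover, a device borrowed from~\cite{BGP} and the end of~\cite[Section~3]{BBGR}. For other recent work on Anosov flows on torus bundles, see~\cite{PZ,Zh}.

Our method uses the fact that the stable bundle of the fiber has even rank (Remark~\ref{rem_parity}). It leaves the following open.

\begin{question}
Does Theorem~\ref{thm_both} hold in the remaining dimensions $n\ge5$?
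\end{question}

Section~\ref{sec_gate} studies a single gluing. Section~\ref{sec_proof} assembles the manifold and proves the three theorems.

\section{Tomter's flow and a twisted Franks--Williams gluing}\label{sec_gate}

\subsection{Flat bundles over Anosov flows}

A linear flow on a normed vector bundle is \emph{hyperbolic} if the bundle is the sum of two invariant subbundles, one uniformly exponentially contracted and the other uniformly exponentially expanded. A non-singular flow on a closed manifold $M$ with generator $X$ is Anosov if and only if its derivative is hyperbolic on the normal bundle $\cN=TM/\R X$. We refer to~\cite{FH} for the standard theory of hyperbolic flows.

\begin{lemma}\label{lem_lift}
Let $\varphi$ be an Anosov flow on a closed manifold $M$. Let $\cV\to M$ be a flat vector bundle with holonomy in $\SL(4,\Z)$ on which parallel transport along $\varphi$ is hyperbolic. Let $E$ be the associated flat bundle with fiber $(\T^4)^k$. Then the horizontal lift $\Phi$ of $\varphi$ to $E$ is Anosov, and it has the same Smale order as $\varphi$.
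\end{lemma}

\begin{proof}
A flow on an affine torus bundle which covers an Anosov flow and is hyperbolic along the fibers is Anosov~\cite[Proposition~2.4]{BBGR}.

The zero section is an invariant copy of $\varphi$. Over a periodic orbit $p$ of $\varphi$, the flow $\Phi$ is the suspension of a hyperbolic toral automorphism. So every periodic orbit over $p$ is equivalent to the copy of $p$ in the zero section. A relation $p\succeq q$ in $M$ holds in the zero section, and a relation in $E$ projects to one in $M$.
\end{proof}

\subsection{Tomter's flow and an involution of the fiber}

Let $G=\SL(2,\R)$ and put
\[
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
n^s(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
n^u(y)=\begin{pmatrix}1&0\\y&1\end{pmatrix}.
\]
Right multiplication by these subgroups is generated by vector fields $X_0$, $H^s$, $H^u$, which satisfy
\[
[X_0,H^s]=H^s,\qquad [X_0,H^u]=-H^u,\qquad [H^s,H^u]=2X_0.
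\]
Let $V$ be the space of real $2\times2$ matrices, on which $G$ acts by left multiplication. We write $v=(v_1,v_2)$, where $v_1$ and $v_2$ are the rows of $v$. With a bar denoting Galois conjugation, the set
\[
\cO=\left\{\begin{pmatrix}\lambda&\mu\\3\bar\mu&\bar\lambda\end{pmatrix}:\lambda,\mu\in\Z[\sqrt2]\right\}
\]
is a lattice in $V$ and an order in the rational quaternion algebra $(2,3)$. This is a division algebra, since $2$ is not a square modulo $3$. Hence $\cO\cap G$ is a cocompact lattice in $G$~\cite[Chapter~5]{Ka}. Fix a torsion-free subgroup $\Gamma$ of finite index in it. It is a closed surface group of genus at least two.

The field $X_0$ generates a transitive Anosov flow on $M_0=\Gamma\backslash G$, a double cover of a geodesic flow. Its strong stable and unstable directions are $H^s$ and $H^u$, and all its weak leaves are dense. The flat bundle
\[
\cV=\Gamma\backslash(G\times V)
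\]
has holonomy in $\SL(\cO)\cong\SL(4,\Z)$. The horizontal lift of $X_0$ to the associated torus bundle is Tomter's flow. On the fiber over $\Gamma g$ we use the coordinate $z=g^{-1}v$ and its Euclidean norm.

\begin{lemma}\label{lem_P}
Let $Q=\left(\begin{smallmatrix}3&1\\-3&0\end{smallmatrix}\right)$ and define $P\colon V\to V$ by
\[
P(v_1,v_2)=(v_2Q^{-1},\,v_1Q).
\]
Then $P$ is an involution of determinant one, $P\cO=\cO$, and $Pa_t=a_{-t}P$. For every $(x,y)\ne(0,0)$, the planes
\[
\{w: w_2=yw_1\}\qquad\text{and}\qquad P\{w: w_1=xw_2\}
\]
are transverse.
\end{lemma}

\begin{proof}
The identities $P^2=I$, $\det P=1$ and $Pa_t=a_{-t}P$ are immediate. Put
\[
J=\begin{pmatrix}0&1\\3&0\end{pmatrix},\qquad D=\begin{pmatrix}1&1\\0&-1\end{pmatrix},
\]
so that $Q=DJ$ and $D^2=I$. The elements of $\cO$ are the pairs $(u,\bar uJ)$ with $u\in\Z[\sqrt2]^2$, and $P(u,\bar uJ)=(\bar uD,uDJ)$ is again of this form.

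The second plane is $\{w: w_2=xw_1Q^2\}$. Since $Q^2$ has trace $3$ and determinant $9$,
\[
\det(yI-xQ^2)=y^2-3xy+9x^2>0.\qedhere
\]
\end{proof}

The group $\Gamma$ contains a positive power of $\mathrm{diag}(3+2\sqrt2,\,3-2\sqrt2)$. So $\gamma=\{\Gamma a_t\}$ is a periodic orbit, of least period $\ell$ say. Choose an epimorphism $\chi\colon\Gamma\to\Z$ with $\chi(a_\ell)=0$. The square of any non-trivial element of $\Gamma$ is conjugate in $G$ to some $a_t$ with $t>0$. We can therefore choose periodic orbits $\sigma_+$ and $\sigma_-$ on which $\chi$ is positive and negative, respectively.

Let $\widehat M=\ker\chi\backslash G$ be the corresponding infinite cyclic cover, with deck transformation $\tau$. Fix a smooth \emph{height} function $h\colon\widehat M\to\R$ with $h\circ\tau=h+1$. Along every lift of $\sigma_+$ the height goes from $-\infty$ to $+\infty$, and along every lift of $\sigma_-$ it goes the other way.

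\subsection{The DA flows}

We use two charts near $\gamma$, with $t\in\R/\ell\Z$:
\[
\psi_+(x,y,t)=\Gamma a_tn^u(y)n^s(x),\qquad
\psi_-(x,y,t)=\Gamma a_tn^s(x)n^u(y).
\]
In both charts $X_0=-x\partial_x+y\partial_y+\partial_t$. In the first $H^s=\partial_x$, and in the second $H^u=\partial_y$. They are joined by the maps
\begin{equation}\label{eq_isotopy}
(x,y,t)\mapsto\Gamma a_tn^u(\theta y)n^s(x)n^u((1-\theta)y),\qquad 0\le\theta\le1,
\end{equation}
which all have the same derivative along $\gamma$. Fix $\delta>0$ so small that all these maps embed the \emph{box} $\{|x|,|y|\le\delta\}$ in a tubular neighborhood of $\gamma$ which misses $\sigma_+\cup\sigma_-$. The \emph{tube} is the set $\{x^2+y^2<r^2\}$, where $r=\delta/2$.

Let $\alpha\colon\R\to[0,1]$ be smooth and even, with $\alpha=1$ on $[0,r]$, $\alpha'<0$ on $(r,\delta)$ and $\alpha=0$ on $[\delta,\infty)$. Put $\beta(x,y)=2\alpha(x)\alpha(y)$. Choose \emph{one} lift $\gamma_0$ of $\gamma$ to $\widehat M$ and lift the charts around it. Define vector fields on $\widehat M$, equal to $X_0$ outside the box, by
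\[
X_+=X_0+\beta x\,H^s\ \text{ in the chart }\psi_+,\qquad
X_-=X_0-\beta y\,H^u\ \text{ in the chart }\psi_-.
\]
On the closed tube, $X_\pm=\pm(x\partial_x+y\partial_y)+\partial_t$. Let $W_\pm$ be the complement in $\widehat M$ of the tube of $\psi_\pm$. The field $X_+$ enters $W_+$ through its boundary torus, and $X_-$ leaves $W_-$ through its boundary torus.

We state the next two lemmas for $W_+$. They hold for $W_-$, with the same proofs, after reversing time and exchanging the roles of $x$ and $y$, of $z_1$ and $z_2$, and of stable and unstable.

\begin{lemma}\label{lem_triangular}
The flow of $X_+$ preserves the line bundle $\cN^s\subset\cN$ spanned by $H^s$ and the plane bundle $\cV^s=\{z_2=0\}\subset\cV$. Along orbit segments in $W_+$, these bundles are uniformly exponentially contracted, while $\cN/\cN^s$ and $\cV/\cV^s$ are uniformly exponentially expanded.
\end{lemma}

\begin{proof}
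Write $b=\beta x$, extended by zero. Parallel transport along $X_+$ is given by
\[
\dot z_1=-\tfrac12z_1-bz_2,\qquad \dot z_2=\tfrac12z_2,
\]
which proves the claims about $\cV$. Next, $[X_+,H^u]\equiv-H^u$ modulo $X_0$ and $H^s$, so $\cN/\cN^s$ is expanded at rate one. Finally $[X_+,H^s]=-\kappa H^s$, where $\kappa=H^sb-1$. Thus the flow multiplies $H^s$ by $\exp\int\kappa$. Outside the box $\kappa=-1$, and inside it
\[
\kappa=\beta-1+x\,\partial_x\beta,\qquad x\,\partial_x\beta\le0 .
\]

Let $B$ be the open set of points whose backward orbit reaches the tube without leaving the interior of the box. We claim that $\kappa<0$ outside $B$. This is clear where $\beta<1$.

Consider a point where $\beta\ge1$. The equations of the flow are $\dot x=(\beta-1)x$ and $\dot y=y$. Along the backward orbit $|x|$ and $|y|$ do not increase and $\beta$ does not decrease. So $(x,y)$ converges to a rest point $(x_\infty,0)$. If $x_\infty=0$, the initial point is in $B$. Otherwise $\beta(x_\infty,0)=1$. Then $\beta=1$ and $x=x_\infty$ on the whole backward orbit, so $\alpha(x)=1/2$ and $\alpha(y)=1$. This gives $\kappa=2x\alpha'(x)<0$, proving the claim.

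By compactness of the box there is $c>0$ with $\kappa\le-2c$ outside $B$. The set $\{\kappa\ge-c\}$ is then a compact subset of $B$, so its points reach the tube within a bounded backward time $t_0$. A forward orbit starting in $W_+$ never meets the tube. Hence $\kappa<-c$ along it after time $t_0$.
\end{proof}

\begin{lemma}\label{lem_escape}
The flow of $X_+$ has the following properties.
\begin{enumerate}
\item There is a dense union of weak stable leaves of $X_0$ in which every forward $X_+$-orbit has unbounded height.
\item If $p\subset W_+$ is a periodic orbit, then each of $W^u(p)$ and $W^s(p)$ contains a full orbit in $W_+$ of unbounded height.
\end{enumerate}
\end{lemma}

\begin{proof}
In coordinates $ga_tn^s(u)$ on a weak stable leaf of $X_0$, the field $X_+$ reads $\dot t=1$, $\dot u=-u+b$. Since $b$ is bounded, a forward $X_+$-orbit stays within bounded distance of any forward $X_0$-orbit in the same leaf. So the lifts of the weak stable leaf of $\sigma_+$ satisfy (1).

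By Lemma~\ref{lem_triangular}, the orbit $p$ is a hyperbolic saddle, and $W^u(p)$ is transverse to the weak stable foliation of $X_0$. Hence it meets one of the leaves in (1). This proves the claim for $W^u(p)$.

Let $F$ be the weak stable leaf of $X_0$ containing $p$, and let $L$ be the component of $F\smallsetminus\gamma_0$ containing $p$. Either $L=F$, or $F$ is the cylinder $\{\psi_+(x,0,t):x\in\R\}$ and $L$ is one of its halves $\pm x>0$. In both cases $L$ is invariant under $X_0$ and $X_+$. Since $\dot t=1$, the orbit $p$ meets every strong stable leaf in $F$. So every point of $L$ is joined to $p$ by a compact strong stable arc missing $\gamma_0$. Such an arc flows into $W_+$ in finite time and then shrinks, by Lemma~\ref{lem_triangular}. Thus $L\subset W^s(p)$.

The weak unstable leaf of $\sigma_+$ is dense in $M_0$, so one of its lifts crosses $L$. It follows that $L$ contains an $X_0$-orbit whose height tends to $-\infty$ in the past. A sufficiently remote backward ray of this orbit misses the box, so it is also a ray of $X_+$. Its $X_+$-orbit is the required one.
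\end{proof}

\subsection{The gate}

Over either chart, use the fiber coordinate $w=a_{-t}v$ on $\cV$. Parallel sections are then of the form $w=a_{-t}v$ with $v$ constant, and the lattice is $a_{-t}\cO$. We have
\begin{equation}\label{eq_planes}
\cV^s=\{w_2=yw_1\}\ \text{ in }\psi_+,\qquad
\cV^u:=\{z_1=0\}=\{w_1=xw_2\}\ \text{ in }\psi_-.
\end{equation}
Glue $\partial W_+$ to $\partial W_-$, together with the bundles, by
\begin{equation}\label{eq_glue}
(x,y,t,w)\longleftrightarrow(x,y,-t,Pw).
\end{equation}
By Lemma~\ref{lem_P}, this respects parallel sections, the lattice and the orientation of the fiber. We use the flows to define collars, so that $X_-$ and $X_+$ fit together into a smooth vector field.

We call the resulting open $3$-manifold $Y$, with its flow and its flat bundle $\cV$, the \emph{gate}. Fix a Riemannian metric on $Y$ and a norm on $\cV$ which are the standard ones outside the two boxes.

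For a linear flow, let $S(q)$ and $U(q)$ denote the spaces of vectors over $q$ whose forward and backward orbits, respectively, are bounded.

\begin{proposition}\label{prop_gate}
At every point $q\in Y$, the fiber of $\cN$ and the fiber of $\cV$ each split as $S(q)\oplus U(q)$. The summands have dimension one for $\cN$ and dimension two for $\cV$. The same holds for the flow of $X_0$ on $\widehat M$.
\end{proposition}

\begin{proof}
The last sentence is clear. Suppose that the whole orbit of $q$ lies in $W_+$. By Lemma~\ref{lem_triangular}, along this orbit each linear flow is block triangular with bounded coefficients, with one uniformly contracting and one uniformly expanding diagonal block. Such a system is hyperbolic, by the graph transform. The same applies to orbits contained in $W_-$.

Any other orbit crosses the gluing torus exactly once, from $W_-$ to $W_+$. We may assume that $q$ is the crossing point. By Lemma~\ref{lem_triangular} and its counterpart for $W_-$, the space $S(q)$ is $\cN^s$ or $\cV^s$, computed in $W_+$. The space $U(q)$ is the line spanned by $H^u$ or the plane $\cV^u$, computed in $W_-$.

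For $\cV$, transversality follows from \eqref{eq_planes} and Lemma~\ref{lem_P}, because $x^2+y^2=r^2\neq0$.

We identify $\cN$ with the tangent plane of the torus. The weak stable leaves in $\psi_+$ are the level sets of $ye^{-t}$, and the weak unstable leaves in $\psi_-$ are those of $xe^{t}$. As the gluing reverses $t$, in the coordinates $\psi_+$ we get
\[
S(q)=\ker(dy-y\,dt),\qquad U(q)=\ker(dx-x\,dt).
\]
With $(x,y)=(r\cos\theta,r\sin\theta)$, the wedge product of these two forms is $-r^2d\theta\wedge dt\ne0$.
\end{proof}

\begin{remark}\label{rem_parity}
Transversality in the fiber holds because $Q^2$ has no real eigenvalue. Real matrices of odd size always have one, and this is the source of our restriction on the dimension.
\end{remark}

\section{Proof of Theorem~\ref{thm_graph}}\label{sec_proof}

\subsection{The manifold}

Fix an integer $H$ such that $|h|\le H$ on the lifted tubular neighborhood of $\gamma_0$, and let $N>2H$ be a large integer. For a vertex $i$ of $\cG$ of degree $d_i$, put
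\[
M_i=\widehat M/\langle\tau^{d_iN}\rangle .
\]
Assign the $d_i$ orbits $\tau^{jN}\gamma_0$, $0\le j<d_i$, to the edges at $i$, once and for all.

Now orient $\cG$. At the orbit assigned to an incoming edge, replace $X_0$ by $X_+$ and remove the tube of $\psi_+$. At the orbit assigned to an outgoing edge, use $X_-$ and $\psi_-$ instead. We call the result the \emph{piece} at $i$. For each edge, glue the two corresponding tori by \eqref{eq_glue}.

We obtain a closed $3$-manifold $M^N$ with a flow $\varphi_N$ and a flat bundle $\cV$ with holonomy in $\SL(4,\Z)$. The manifold is orientable, since \eqref{eq_glue} reverses the orientation of the torus. Near each torus we use the metric and the norm chosen on $Y$.

\begin{lemma}\label{lem_same}
Up to isomorphism, the manifold $M^N$, with its flat bundle and lattice, does not depend on the orientation of $\cG$.
\end{lemma}

\begin{proof}
Reversing an edge exchanges $\psi_+$ and $\psi_-$ at both of its ends. The isotopy \eqref{eq_isotopy} extends to an ambient isotopy supported in the tubular neighborhood. It lifts to $\cV$ by parallel transport, and this lift preserves the coordinates $(x,y,t,w)$. So the pieces, with their bundles and boundary coordinates, are isomorphic for the two orientations. Formula \eqref{eq_glue} is symmetric in the two sides because $P^2=I$. Finally, the diffeomorphism type of a glued manifold does not depend on the collars.
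\end{proof}

Since $\cG$ has finitely many orientations, we may fix one and prove that it gives the required flow for all large $N$.

\subsection{The Anosov property}

We use the following theorem of Sacker and Sell~\cite{SS}. \emph{If a linear flow over a compact space has no non-zero bounded orbit, then it is hyperbolic over every minimal set. If moreover the stable dimension is the same over all minimal sets, then it is hyperbolic.} The compactness argument below is in the spirit of Ma\~n\'e~\cite{Ma}.

\begin{proposition}\label{prop_anosov}
For all large $N$, the linear flows on $\cN$ and $\cV$ over $\varphi_N$ are hyperbolic, with stable dimensions one and two and with constants independent of $N$.
\end{proposition}

\begin{proof}
Let $A^t$ be either linear flow, and let $2j$ be the rank of its bundle. There is $C$, independent of $N$, with $\|A^t\|\le e^{C|t|}$.

Consider points $q_N\in M^N$ with $N\to\infty$, and pass to a subsequence. If their distances to the gluing tori stay bounded, then larger and larger neighborhoods of $q_N$ are identified with subsets of $Y$. If these distances tend to infinity, then such neighborhoods are identified with subsets of $(\widehat M,X_0)$, and we translate $q_N$ into a compact set by a power of $\tau$. In both cases we may assume that $q_N$ converges. The linear flow along the orbit of $q_N$ then converges, uniformly on bounded time intervals, to one described by Proposition~\ref{prop_gate}.

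It follows that there is $T>0$ such that, for all large $N$ and every vector $\xi$,
\begin{equation}\label{eq_double}
\max_{|t|\le T}\|A^t\xi\|\ge2\|\xi\|.
\end{equation}
Indeed, otherwise a limit of unit vectors violating \eqref{eq_double}, with $T,N\to\infty$, would be a non-zero vector of $S(q)\cap U(q)$ in one of the two models. In particular, $A^t$ has no non-zero bounded orbit.

Suppose that $\xi$ has bounded forward orbit, and put $f(t)=\sup_{s\ge t}\|A^s\xi\|$. By \eqref{eq_double}, $f(t+T)\le f(t)/2$. Hence $f(0)$ is attained on $[0,T]$, and
\[
\|A^t\xi\|\le2e^{CT}\,2^{-t/T}\|\xi\|\qquad(t\ge0).
\]
This estimate is uniform in $N$, so it passes to the limits above. By Proposition~\ref{prop_gate}, for large $N$ we must have $\dim S(q)\le j$ at every point of $M^N$. In the same way $\dim U(q)\le j$, with the corresponding backward estimate.

Over a minimal set these two dimensions add up to $2j$, so both are equal to $j$. The theorem of Sacker and Sell now gives hyperbolicity. The rates are uniform by the estimate above. Together with the bound on $\|A^t\|$, they also give a uniform lower bound on the angle between $S$ and $U$.
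\end{proof}

\subsection{The Smale order}

An \emph{$\varepsilon$-chain} from $q$ to $q'$ is a finite sequence of orbit segments of duration at least one, such that the first starts at $q$, each ends within $\varepsilon$ of the start of the next, and the last ends within $\varepsilon$ of $q'$.

The flows $\varphi_N$ have uniformly bounded local geometry and uniform hyperbolicity constants. So the shadowing theorem gives $\varepsilon>0$, independent of $N$, such that for periodic orbits $p$ and $p'$
\begin{equation}\label{eq_shadow}
\text{an $\varepsilon$-chain from a point of $p$ to a point of $p'$ implies } p\succeq p'.
\end{equation}

The subgroup $\ker\chi$ is non-trivial and normal in $\Gamma$, so its limit set is the whole circle. Hence periodic orbits of $X_0$ are dense in $\widehat M$. As $\widehat M$ is connected, any two of its points are joined by an $\varepsilon$-chain of $X_0$. By compactness and $\tau$-invariance, there is an integer $R$ such that, for every $j\in\Z$, any two points with heights in $[j,j+1]$ are joined by such a chain with heights in $[j-R,j+R]$.

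Put $K=H+R+1$ and assume $N>2K+1$. Call a point of a piece \emph{deep} if its height is at distance at least $K$ from $N\Z$. For each vertex $i$, let $o_i$ be a lift of $\sigma_+$ to $M_i$. It misses all the boxes, so it is a periodic orbit of $\varphi_N$, and it contains deep points.

\begin{proposition}\label{prop_order}
Every periodic orbit of $\varphi_N$ is equivalent to some $o_i$. Moreover, $o_i\succeq o_{i'}$ if and only if there is a directed path from $i$ to $i'$ in $\cG$.
\end{proposition}

\begin{proof}
\emph{Deep points.} Any two deep points of the same piece are joined by an $\varepsilon$-chain of $\varphi_N$. Between two consecutive multiples of $N$ this follows from the choice of $R$, because the chains in question miss the boxes. To pass a multiple of $N$ in either direction, follow a lift of $\sigma_+$ or $\sigma_-$.

\smallskip\noindent
\emph{Periodic orbits.} Let $p$ be a periodic orbit. If it contains a deep point of the piece at $i$, then it is equivalent to $o_i$ by \eqref{eq_shadow}.

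Otherwise $p$ stays in the region $\{|h|<K\}$ around one gluing torus, which we identify with a subset of $Y$. No orbit of $Y$ crosses the torus twice, so $p$ lies on one side of it, in the piece at some vertex $i$. By Lemma~\ref{lem_escape}(2), an orbit of $W^u(p)$ in $Y$ reaches $\{|h|=K\}$ on that side. Until it first does so it is also an orbit of $\varphi_N$. This gives an $\varepsilon$-chain from $p$ to a deep point of the piece at $i$. Using $W^s(p)$ gives a chain in the opposite direction. Again $p$ is equivalent to $o_i$.

\smallskip\noindent
\emph{Edges.} Consider an edge from $i$ to $i'$ and the gluing torus of $Y$. It carries the traces of the weak stable foliation of $W_+$ and of the weak unstable foliation of $W_-$. We saw in the proof of Proposition~\ref{prop_gate} that they are transverse. By Lemma~\ref{lem_escape}(1), a dense set of leaves of the first consists of points whose forward orbit has unbounded height. A dense set of leaves of the second has the same property in backward time. Two such leaves meet. The orbit through their intersection contains a segment of $\varphi_N$ going from a deep point at $i$ to a deep point at $i'$. So $o_i\succeq o_{i'}$ by \eqref{eq_shadow}, and the same follows for directed paths.

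Conversely, an orbit in $W^u(o_i)\cap W^s(o_{i'})$ goes from the piece at $i$ to the piece at $i'$. It crosses each gluing torus in the direction of the corresponding edge, so it determines a directed path.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_graph}]
Choose $N$ large enough for all orientations of $\cG$. Let $E\to M^N$ be the flat bundle with fiber $(V/\cO)^k$ associated with $\cV$. It is orientable, and by Lemma~\ref{lem_same} its diffeomorphism type does not depend on the orientation of $\cG$. By Proposition~\ref{prop_anosov} and Lemma~\ref{lem_lift}, the horizontal lift of $\varphi_N$ is Anosov, with strong bundles of dimension $1+2k$. Its Smale order is given by Proposition~\ref{prop_order}.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm_posets} and~\ref{thm_both}}

Take the Cartesian product of the Hasse diagrams of $P_1,\dots,P_m$ and of one extra edge, and double every edge. Call the resulting graph $\cG$.

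Given $i$, orient both copies of each edge in the direction of the $i$-th factor from the larger element of $P_i$ to the smaller. Give opposite orientations to the two copies of every other edge. Since all the factors are connected, the strongly connected components are the fibers of the projection to $P_i$, and they are ordered as in $P_i$.

Theorem~\ref{thm_graph} now gives the flows $\Phi_i$ on a single manifold $E$. A closed $3$-manifold with an Anosov flow is aspherical, and hence so is a torus bundle over it. This proves Theorem~\ref{thm_posets}. Theorem~\ref{thm_both} is the case in which $P_1$ is a point and $P_2$ is a chain with two elements. \qed

\begin{remark}
The transitive flow in Theorem~\ref{thm_both} can be taken volume preserving. By Asaoka~\cite{As}, the transitive flow $\varphi_N$ is orbit equivalent to a smooth volume preserving Anosov flow. Transport $\cV$ by the orbit equivalence. Parallel transport is still hyperbolic, and the horizontal lift preserves volume. The total space is diffeomorphic to $E$, because a homeomorphism of closed $3$-manifolds is homotopic to a diffeomorphism.
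\end{remark}

\end{document}
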